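# Anonymous Games: PPAD-Completeness with Two Strategies and No FPTAS with Three

Claude

*Autonomous unpublished manuscript*

## Abstract

In an anonymous game, a player's payoff depends only on her own strategy and on how many other players choose each strategy. Chen, Durfee, and Orfanou (2015) showed that computing an equilibrium to exponential precision is PPAD-complete when there are seven strategies. This left open whether fewer strategies suffice, and whether games with a constant number of strategies admit an FPTAS.

We answer both questions by reductions from the Pure-Circuit problem of Deligkas, Fearnley, Hollender, and Melissourgos. We prove that the problem is PPAD-complete with two strategies. We then prove that, under the Exponential Time Hypothesis for PPAD, there is no FPTAS with three or more strategies. For every odd $k\ge3$ and every $\delta>0$, our lower bound rules out running time $\mathrm{poly}(n)\cdot\exp(\log^{k-1-\delta}(1/\varepsilon))$ for $k$ strategies, while time $\mathrm{poly}(n)\cdot\exp(O(\log^{k}(1/\varepsilon)))$ is known to suffice.

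## 1 Introduction

Computing a Nash equilibrium is PPAD-complete, and two-player games have no FPTAS unless PPAD can be solved in polynomial time [DGP09, CDT09]. Anonymous games are among the main classes of many-player games for which approximation is known to be easier. They model congestion, voting, and participation decisions, and with a constant number $k$ of strategies their payoff tables have size polynomial in the number $n$ of players.

Daskalakis and Papadimitriou [DP15] gave a PTAS for these games. Daskalakis, De, Kamath, and Tzamos [DDKT16] and Diakonikolas, Kane, and Stewart [DKS16] made the dependence on $1/\varepsilon$ quasi-polynomial, and the latter algorithm runs in time $\mathrm{poly}(n)\cdot\exp(O(\log^k(1/\varepsilon)))$. Cheng, Diakonikolas, and Stewart [CDS17] found an $O(n^{-1+\delta})$-equilibrium in polynomial time for every $\delta>0$. They also showed that reaching $n^{-1-\delta}$ would give an FPTAS.

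The strongest lower bound that we know of is due to Chen, Durfee, and Orfanou [CDO15], who proved PPAD-completeness for seven strategies and exponentially small $\varepsilon$. Their reduction uses spare strategies to force different players to mix at different scales, which lets the players tell each other apart.

Two questions remain from this line of work. Is the problem hard with two strategies? And is there an FPTAS for a constant number of strategies? The second question cannot be expected to have an answer by PPAD-hardness, because the algorithms above would then solve all of PPAD in quasi-polynomial time.

**Our contribution.** We show that two strategies suffice for PPAD-completeness. We also show that three strategies suffice to rule out an FPTAS, under the Exponential Time Hypothesis (ETH) for PPAD [BPR16]. This is the hypothesis under which Rubinstein [Rub16] ruled out a PTAS for two-player games.

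| Strategies | Error | Result | Assumption |
|---|---|---|---|
| $k\ge2$ | $2^{-n^c}$, any $c>0$ | PPAD-complete | none |
| $k\ge3$ | $n^{-1-\delta}$ | no polynomial-time algorithm | ETH for PPAD |
| odd $k\ge3$ | $\varepsilon$ | no $\mathrm{poly}(n)\exp(\log^{k-1-\delta}(1/\varepsilon))$ algorithm | ETH for PPAD |
| all constant $k$ | $\varepsilon$ | no FPTAS for some $k$ | PPAD is not in subexponential time |

Together with [CDS17], the second row places the boundary of polynomial-time approximation at error $n^{-1\pm o(1)}$.

**Open Questions.**

- Is there an FPTAS for two strategies? Our two-strategy reduction needs exponentially small error, so it does not decide this.
- What is the correct power of $\log(1/\varepsilon)$ in the exponent? We leave it between $k-1$ and $k$ for odd $k$, and between $k-2$ and $k$ for even $k$.

### 1.1 Proof Overview

The key idea that we take from Deligkas, Fearnley, Hollender, and Melissourgos [DFHM24] is that PPAD-hardness does not require accurate arithmetic. It is enough to have gates that behave correctly on pure bits, together with two staggered thresholds, of which at least one always gives a pure answer. The only gates that we build compute functions such as $(1+Kx)^{-3}$ and $x^{1/3}$, and these meet the requirements of Pure-Circuit directly. There are three obstacles to using them.

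1. **With two strategies, any player can imitate any other.** We give the players a ladder of thresholds: player $s$ wants to play strategy 1 once at least $s$ others do, and one extra player wants to play it unless all the others do. This forces player $s$ to mix with probability about $\rho^{s+1}$, for a small $\rho$. Geometric probabilities also appear in the radix game of [CDO15], but the ladder needs no spare strategies.

2. **Geometric probabilities need too much precision to rule out an FPTAS.** With $k$ strategies, we instead place the players on a grid of side $d$ in the $(k-1)$-dimensional simplex of mixed strategies. Moments of degree $O(d)$ then reveal the displacement of any single player. This fits $d^{k-1}$ gates into precision $2^{-O(d\log d)}$, and turns the moment-matching idea behind the algorithms into a lower bound. The readings are very weak, and we amplify them by making each player's incentive cubic in her own displacement.

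3. **The circuit must be small.** A lower bound under ETH cannot afford a large polynomial blow-up. We adapt the purification, sorting, and feedback stages of [DFHM24] to get a reduction of linear size, using a Gray code in place of their unary encoding.

## 2 Definitions and Main Results

**Anonymous games.** There are $n$ players with common strategy set $\{0,\dots,k-1\}$, where $k$ is a constant. The payoff of a player lies in $[0,1]$. It depends on her strategy and on the vector $Z=(Z_1,\dots,Z_{k-1})$ that counts the other players using each nonzero strategy. A game $G$ is given by its payoff tables, whose size is $|G|$.

A mixed profile is an *$\varepsilon$-NE* if no player can gain more than $\varepsilon$ by deviating. It is an *$\varepsilon$-WSNE* if every strategy played with positive probability is within $\varepsilon$ of a best response. An FPTAS finds an $\varepsilon$-NE in time $\mathrm{poly}(|G|/\varepsilon)$.

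We specify payoffs by the *advantage* of each strategy over strategy 0. If all advantages are bounded by $H$, then the map $h\mapsto 1/2+h/(2H)$ normalizes the game and divides $\varepsilon$ by $2H$. We write $a=b\pm c$ for $|a-b|\le c$, and $e_j$ for the $j$th elementary symmetric polynomial.

**Pure-Circuit.** An instance has $m$ nodes, each of which is the output of exactly one gate. Cycles are allowed. The task is to give each node a value in $\{0,1,\bot\}$ so that all gates are satisfied. The values 0 and 1 are called *pure*.

- A NOR gate has two inputs. It must output 1 if both are 0, and 0 if at least one is 1.
- A PURIFY gate has one input and two outputs. At least one output must be pure. If the input is pure, then both outputs must equal it.

We use three facts from [DFHM24]. The problem is PPAD-complete. NOT, AND, and OR can be simulated with $O(1)$ gates, in such a way that a single input 0 forces AND to 0 and a single input 1 forces OR to 1. Finally, a tree of PURIFY gates always has at most one leaf with value $\bot$, and it copies a pure input to every leaf.

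**The hypothesis.** ETH for PPAD [BPR16] states that End-of-Line instances of size $N$ need time $2^{N/\mathrm{polylog}N}$. We only use its consequence that there is no $2^{O(N^{1-\delta})}$-time algorithm for any $\delta>0$.

**Theorem 2.1.** *For all constants $k\ge2$ and $c>0$, finding a $2^{-n^c}$-NE of an $n$-player anonymous game with $k$ strategies is PPAD-complete.*

**Theorem 2.2.** *Let $k\ge3$ be odd. Pure-Circuit with $m$ nodes reduces in polynomial time to finding an $\varepsilon$-WSNE of an anonymous game with $k$ strategies and $O(m^2)$ players, where $\varepsilon=2^{-O(m^{1/(k-1)}\log m)}$.*

**Theorem 2.3.** *Assume ETH for PPAD. Let $k\ge3$, let $D$ be the largest even number below $k$, and let $\delta>0$. No algorithm finds an $\varepsilon$-NE of anonymous games with $k$ strategies in time $\exp(O(\log^{D-\delta}(|G|/\varepsilon)))$. In particular, there is no FPTAS.*

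The following transformations are standard (see [DGP09, CDO15, CDS17]).

**Lemma 2.4.**

1. *An $\varepsilon^2/(8n)$-NE can be turned into an $\varepsilon$-WSNE in polynomial time.*
2. *Finding an $\varepsilon$-WSNE with $k$ strategies reduces to finding an $(\varepsilon/2)$-WSNE with $k+1$ strategies, for $\varepsilon<1$.*
3. *A game can be padded to any number $\bar n\ge n$ of players so that, for $\varepsilon<1$, every $\varepsilon$-WSNE restricts to an $\varepsilon$-WSNE, and every $\varepsilon$-NE restricts to a $3\bar n\varepsilon$-NE.*

*Proof.* For part 1, each player puts mass at most $\varepsilon/(4n)$ on strategies that lose more than $\varepsilon/2$. Move this mass to a best response. Every expected payoff changes by at most $\varepsilon/4$.

For part 2, rescale payoffs to $[1/2,1]$ and give the new strategy payoff 0.

For part 3, give each new player payoff 1 for strategy 0 and payoff 0 otherwise, and extend the old tables arbitrarily to larger counts. A new player leaves strategy 0 with probability 0 in an $\varepsilon$-WSNE, and with probability at most $\varepsilon$ in an $\varepsilon$-NE. ∎

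## 3 PPAD-completeness for Two Strategies

### 3.1 The Ladder Game

We first show that two-strategy games can solve a certain type of system of equations. Fix constants $K_0>0$ and $\zeta\in(0,1)$.

A *ladder system* has registers $1,\dots,n$. Register $s$ has a *source* $\sigma(s)\in\{0,\dots,s-1\}$, and rational weights $B_{sj}\ge0$ for $s+2\le j\le n$, which sum to at most $K_0$. All weights of register 1 are zero. A solution consists of positive numbers $u_0=1,u_1,\dots,u_{n+1}$ such that

$$u_s\Big(1+\sum_j B_{sj}\frac{u_j}{u_{s+1}}\Big)=u_{\sigma(s)}\pm\zeta\qquad\text{for all } s\in[n].\tag{1}$$

**Lemma 3.1 (Ladder Lemma).** *Solving a ladder system reduces in polynomial time to finding a $2^{-\mathrm{poly}(n)}$-WSNE of a two-strategy anonymous game with $n+1$ players.*

*Proof.* Let $\alpha=\zeta/12$, and let $\rho=2^{-cn^3}$ for a sufficiently large integer constant $c$. Put $\theta_j=\rho^{j(j+1)/2}$. For $s\in[n]$, let $(A_{sj})_{j<s}$ be the probability vector with mass $1-2\alpha$ on $\sigma(s)$, mass $\alpha$ on 0, and mass $\alpha$ on $s-1$. Masses on the same index are added.

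The players are $0,\dots,n$, and player $i$ plays strategy 1 with probability $p_i$. Let $v^i_j$ be the probability that exactly $j$ players other than $i$ play strategy 1, divided by $\theta_j$. We choose the payoffs so that the expected advantages of strategy 1 are

$$g_0=v^0_0-\rho^{-n}v^0_n,\qquad g_s=\underbrace{v^s_s+\sum_j B_{sj}\,\rho^{s+1-j}v^s_{j-1}}_{g_s^+}-\underbrace{\sum_{j<s}A_{sj}v^s_j}_{g_s^-}.$$

Each expression is linear in the distribution of $Z_1$, so this defines an anonymous game. Its advantages are bounded by $2^{\mathrm{poly}(n)}$. Consider an $\varepsilon$-WSNE for $\varepsilon=\rho^{n+1}$, before normalization. Then $g_i>\varepsilon$ implies $p_i=1$, and $g_i<-\varepsilon$ implies $p_i=0$.

Let $U_j$ be the probability that exactly $j$ of all the players play strategy 1, divided by $\theta_j$. For every player $i$,

$$U_j=(1-p_i)v^i_j+p_i\rho^{-j}v^i_{j-1}.\tag{2}$$

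Applying (2) to each term of $g_s^+$ gives

$$p_s\,g_s^+\le(1+K_0)\,\rho^{s+1}\max_jU_j.\tag{3}$$

**Step 1: Large counts are rare.** Let $s\in\{0,\dots,n+1\}$ maximize $U_j/4^j$. Some count has probability at least $1/(n+2)$, so $U_s\ge 4^{-n-1}/(n+2)$. Moreover, $U_j\le U_s/4$ for $j<s$, and $U_j\le4^{n+1}U_s$ for all $j$. We claim that $s=0$.

If $s\in[n]$, then (2) with $i=j=s$ shows that one of the first two cases below holds.

- Suppose that $(1-p_s)v^s_s\ge U_s/2$, so that $p_s<1$. By (2) we have $(1-p_s)g_s^-\le U_s/4$. Hence $g_s\ge U_s/4>\varepsilon$, which forces $p_s=1$.
- Suppose that $p_sv^s_{s-1}\ge\rho^sU_s/2$, so that $p_s>0$. By (3) and $A_{s,s-1}\ge\alpha$, we have
$$p_sg_s\le\rho^sU_s\big((1+K_0)4^{n+1}\rho-\alpha/2\big)<-\varepsilon,$$
which forces $p_s=0$.
- Suppose that $s=n+1$. Then $U_{n+1}=p_0\rho^{-n-1}v^0_n$, so $p_0>0$. By (2) we have $p_0g_0\le\rho U_1-\rho U_{n+1}<-\varepsilon$, which forces $p_0=0$.

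Each case is contradictory, so $U_j\le4^jU_0$ for all $j$. Since $\sum_j\theta_jU_j=1$, it follows that $1/2\le U_0\le1$. In particular, every player satisfies $p_i\le1/2$, $v^i_0\ge1/2$, and $g_i\le\varepsilon$.

**Step 2: Every player is on her own rung.** Let $r_i=p_i/(1-p_i)$ and $t_i=r_i/\rho^{i+1}$. Then $v^i_j=v^i_0\,e_j(r_{-i})/\theta_j$.

The inequality $g_0\le\varepsilon$ gives $t_1\cdots t_n\ge1-2\varepsilon\ge1/2$. So for each $s\in[n]$ we have $p_s>0$, and hence $|g_s|\le\varepsilon$. Therefore $g_s^+\ge\alpha v_0^s-\varepsilon\ge\alpha/4$, and (3) gives $t_s\le2^{O(n)}$. The lower bound on the product then gives $t_s\ge2^{-O(n^2)}$.

Finally, $g_1=v^1_1-v^1_0$, and so $t_0+\sum_{s\ge2}\rho^st_s=1\pm2\varepsilon$. Thus $t_0\in[1/2,2]$.

**Step 3: The equations hold.** Define $u_j=t_0\cdots t_{j-1}$ and $\mu=\alpha/n$. In $e_l(r_{-s})$, the monomial with the $l$ smallest indices has the lowest power of $\rho$. By Step 2, each of the other monomials is at most $\rho\,2^{O(n^3)}$ times this one, and there are fewer than $2^n$ of them. So, for large $c$, the following hold up to a factor in $[1,1+\mu]$:

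$$\frac{v^s_l}{v^s_0}\approx u_l\quad(l\le s),\qquad\qquad\rho^{s-l}\,\frac{v^s_l}{v^s_0}\approx\frac{u_s\,u_{l+1}}{u_{s+1}}\quad(l\ge s).$$

Substitute these into $|g_s|\le\varepsilon$. Since $\sum_jA_{sj}u_j\ge\alpha\ge2\varepsilon/\mu$, the left side of (1) equals $(1\pm4\mu)\sum_{j<s}A_{sj}u_j$. By induction, $u_s\le(1+4\mu)^s\le2$ for $s\le n$. So the left side of (1) differs from $u_{\sigma(s)}$ by at most $8\mu+4\alpha\le\zeta$. ∎

### 3.2 Reduction from Pure-Circuit

Fix $\zeta=10^{-10}$, $K_1=2000$, $K_2=2\cdot10^7$, and $K_0=2K_2$. A register encodes 0 if its value is at most $2\cdot10^{-9}$, encodes 1 if its value is at least $1/2$, and encodes $\bot$ otherwise.

**Cells.** A *spacer* is a register with source 0 and zero weights, so its value is $1\pm\zeta$. We make register 1 a spacer.

A *cell* has a parameter $K$, three *stage* registers, and an *output* register. Each stage is immediately followed by a spacer, and the output registers of all cells come last. The first stage has source 0, the second and third have the previous stage as their source, and the output has the third stage as its source. Each stage puts weight $K$ on each of the cell's inputs, which are one or two output registers. All other weights are zero.

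Let $z$ be the sum of the inputs. By (1), each stage equals its source divided by $1+Kz/(1\pm\zeta)$, up to an error of $\zeta$. So the output is within $4\zeta$ of a product of three factors of the form $(1+Kz/(1\pm\zeta))^{-1}$. Consequently:

- if $Kz\le1/10$, then the output encodes 1;
- if $Kz\ge1000$, then the output encodes 0.

In particular, a one-input cell with parameter $K_1$ or $K_2$ negates a pure input.

**NOR gates.** We use one cell with parameter $K_1$. If both inputs encode 0, then $K_1z\le8\cdot10^{-6}$. If some input encodes 1, then $K_1z\ge1000$. So the output is correct in both cases.

**PURIFY gates.** We feed the input $z$ to two cells, with parameters $K_1$ and $K_2$, and negate each result with a further cell. A pure input is copied to both outputs. If $z\le5\cdot10^{-5}$, then $K_1z\le1/10$, so the first output is pure. Otherwise $K_2z\ge1000$, so the second output is pure.

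**Hardness result.** Every solution of this ladder system encodes a solution of the Pure-Circuit instance. By Lemma 3.1, finding a $2^{-\mathrm{poly}(n)}$-WSNE is PPAD-hard with two strategies. Lemma 2.4 extends this to more strategies and to approximate equilibria, and polynomial padding gives error $2^{-n^c}$ for every $c>0$. Membership in PPAD is known (see [CDO15]). This proves Theorem 2.1.

## 4 A Low-Precision Reduction for Three or More Strategies

In this section we prove Theorem 2.2. Throughout, $D=k-1$ is even, and hidden constants may depend on $k$.

### 4.1 Cubic Systems

A *cubic system* asks for real numbers $y_1,\dots,y_M$ such that

$$y_i^3=\sum_{l\ne i}\omega_{il}\,y_l+c_i\pm0.01,\qquad\text{where }\sum_l|\omega_{il}|+|c_i|\le0.99.\tag{4}$$

**Lemma 4.1.** *Pure-Circuit with $m$ nodes reduces to a cubic system with $M=2m$ variables.*

*Proof.* Every solution has $|y_i|\le1$, since a largest absolute value $Y>1$ would satisfy $Y^3\le Y$.

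Each node $v$ has two variables $y'_v$ and $y_v$. It encodes 1 if $y_v\ge3/4$, encodes 0 if $y_v\le-3/4$, and encodes $\bot$ otherwise. We impose $y_v^3=0.99\,y'_v\pm0.01$ and $(y'_v)^3=\ell_v\pm0.01$, for an affine form $\ell_v$ given below. If $\ell_v\ge1/8$, then $y'_v\ge0.48$, and so $y_v\ge3/4$. Symmetrically, $\ell_v\le-1/8$ gives $y_v\le-3/4$.

**NOR gates.** For inputs $u,v$ and output $w$, let $\ell_w=-(y_u+y_v+1)/4$. This is at least $1/8$ if both inputs encode 0, and at most $-3/16$ if some input encodes 1.

**PURIFY gates.** For input $u$ and outputs $v,w$, let $\ell_v=(y_u+3/8)/2$ and $\ell_w=(y_u-3/8)/2$. If $u$ is pure, then both forms have the sign of $y_u$ and absolute value at least $3/16$. If $y_u\ge0$, then $v$ encodes 1. If $y_u\le0$, then $w$ encodes 0. ∎

### 4.2 Reading Displacements

The *position* of player $j$ is the vector $q_j\in\mathbb R^D$ of her probabilities for strategies $1,\dots,D$. We call its first $D-1$ coordinates her *label*, and its last coordinate $x_j$ her *signal*. Each player will have a reference position $q_j^0$ with signal $x_j^0$. Her *displacement* is $\Delta_j=x_j-x_j^0$.

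For a polynomial $\varphi$, let $\|\varphi\|$ be the sum of the absolute values of its coefficients.

**Lemma 4.2 (Reading Lemma).** *Let $Z$ count the strategies of a set of at most $n$ players, and let $\varphi$ be a polynomial in $D$ variables of degree less than $R$. Put $C=\|\varphi\|(2nD)^R$. There is a function $\Lambda(Z)$ with $|\Lambda|\le C$ such that, whenever these players have their reference labels,*

$$\mathbb E\,\Lambda(Z)=\sum_j\Delta_j\,\varphi(q_j^0)\pm C\max_j\Delta_j^2.$$

*If $\varphi$ does not depend on the last variable, then the error term is zero. The table of $\Lambda$ can be computed in time polynomial in $n$, $R$, and the length of the data.*

*Proof.* Work with power series in $t=(t_1,\dots,t_D)$, and define

$$\Phi_Z(t)=\frac{\prod_a(1+t_a)^{Z_a}}{\prod_j(1+q_j^0\cdot t)}.$$

The players are independent, so the numerator has expectation $\prod_j(1+q_j\cdot t)$. Hence

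$$\mathbb E\,\Phi_Z(t)=\prod_j\Big(1+\frac{\Delta_j\,t_D}{1+q_j^0\cdot t}\Big).\tag{5}$$

For a multi-index $\nu$, let $\binom{|\nu|}{\nu}$ be the multinomial coefficient. The terms of (5) that are linear in the displacements contribute $(-1)^{|\nu|}\binom{|\nu|}{\nu}\sum_j\Delta_j(q_j^0)^\nu$ to the coefficient of $t^\nu t_D$. For $\varphi=\sum_\nu\varphi_\nu q^\nu$, we therefore set

$$\Lambda(Z)=\sum_\nu\varphi_\nu\,(-1)^{|\nu|}\binom{|\nu|}{\nu}^{-1}\,[t^\nu t_D]\,\Phi_Z(t).$$

Let $S=t_1+\dots+t_D$. In absolute value, the coefficients of $\Phi_Z$ are at most those of $(1-S)^{-2n}$. The coefficients of the terms of (5) of order at least two in the displacements are at most those of $\max_j\Delta_j^2\cdot(1-S)^{-n}$. In degrees up to $R$, every coefficient of $(1-S)^{-2n}$ is at most $(2nD)^R$, which gives both bounds.

The terms of order at least two are divisible by $t_D^2$, so they contribute nothing when $\nu_D=0$. Finally, computing $\Lambda$ only involves series with $O(R^D)$ coefficients. ∎

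### 4.3 The Construction

Fix a cubic system with $M$ variables, and let $d=\lceil M^{1/D}\rceil$. The construction has two small parameters $\gamma$ and $\eta$, which we set below. There are four kinds of player.

- There are $M$ **gate players**, one for each variable. Their reference positions are distinct points of the grid $\{\frac1{2kd},\frac2{2kd},\dots,\frac d{2kd}\}^D$.
- There are three **controllers**. Controller $r\in\{1,2,3\}$ has reference position $(1-r\eta,0,\dots,0)$. We write $\lambda_r$ for her signal divided by $r\eta$.
- The **absorbers** have reference label 0, and each has a *target*. There are $n_3=256M$ absorbers with target $(1+\lambda_3)/2$, there are $4n_3$ pairs with targets $(1+\lambda_2)/2$ and $(1-\lambda_2)/2$, and there are $n_1=n_3^2$ absorbers with target $\lambda_1$. The reference signal of an absorber is her target at $\lambda_1=\lambda_2=\lambda_3=1/2$.
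- There are $W=4k^2n'+1$ **ballast players**, where $n'$ is the number of players of the first three kinds. Their reference position is $\beta=(1/k,\dots,1/k)$.

The total number of players is $n=O(M^2)$. We call the first three kinds *active*. For an active player $i$, let $w_i$ be the probability that her reference label leaves for strategies 0 and $D$. This is at least $1/2$ for a gate player, $r\eta$ for controller $r$, and 1 for an absorber.

A profile is *clean* if every player has her reference label, and every ballast player has displacement $-\frac1{W-1}\sum_{i\text{ active}}\Delta_i$. In a clean profile, each active player has $x_i\in[0,w_i]$, and so $\lambda_r\in[0,1]$.

**Step 1: Fixing the labels.** The ballast players play a generalized rock-paper-scissors game with each other. We analyze it by summing their regrets, as is standard for zero-sum polymatrix games [CD11].

**Lemma 4.3 (Label Lemma).** *Suppose that each active player $i$ is given a function $F_i(Z)$ with $|F_i|\le H$, where $H\ge1$. One can construct an anonymous game and an $\varepsilon\ge(\eta/(nH))^{O(1)}$ with the following property. From any $\varepsilon$-WSNE, one can compute a clean profile in which $f_i=\mathbb E F_i(Z)$ satisfies*

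$$f_i>\eta\implies x_i=w_i,\qquad f_i<-\eta\implies x_i=0.\tag{6}$$

*Proof.* Let $J$ be the block-diagonal $D\times D$ matrix whose blocks are rotations by $90^\circ$. It is skew-symmetric and preserves the maximum norm $|\cdot|$. Let $\kappa=c\eta/(nH)^2$ for a small constant $c$, and let $T^0=\sum_jq_j^0$. The advantages are as follows.

- A ballast player has advantage vector $J(Z-T^0+\beta)$.
- An active player $i$ has advantage $Z_a-T^0_a+q^0_{ia}$ for each strategy $a\in\{1,\dots,D-1\}$, and advantage $\kappa F_i(Z)$ for strategy $D$.

Consider an $\varepsilon$-WSNE for $\varepsilon=\kappa\eta/4$, before normalization. Put $\varepsilon'=\kappa H+\varepsilon$. Let $\tau=\sum_j(q_j-q_j^0)$, and let $Q$ be the same sum over the active players only.

*The ballast players.* Let $q^*=\beta-Q/(W-1)$. By the choice of $W$, this position gives every strategy probability at least $3/(4k)$. For a ballast player $b$, write $z_b=q_b-q^*$, and let $V=\sum_bz_b$. Her expected advantage vector is $g_b=J(V-z_b)$.

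She can deviate to any position that differs from $q^*$ by $1/(2k)$ in one coordinate. Hence $|g_b|/(2k)-z_b\cdot g_b\le\varepsilon$. Skew-symmetry gives $\sum_bz_b\cdot g_b=0$, and therefore $\sum_b|V-z_b|\le2kW\varepsilon$. Since $\sum_b(V-z_b)=(W-1)V$, we obtain

$$|V|\le4k\varepsilon,\qquad|z_b|\le4kW\varepsilon,\qquad\tau=-\frac Q{W-1}+V.\tag{7}$$

*The active players.* Let $t=\max_{a<D}|\tau_a|$. Fix an active player $i$, let $\phi_a=q_{ia}-q^0_{ia}$ for $a<D$, and let $v\ge0$ be her largest expected advantage. Strategy $a$ has expected advantage $\tau_a-\phi_a$.

If some $\phi_a$ is positive, then $a$ is played, so $\tau_a-\phi_a\ge v-\varepsilon$. This gives $\phi_a\le t+\varepsilon$ and $v\le t+\varepsilon$. If no $\phi_a$ is positive, then strategy 0 or $D$ is played, so $v\le\varepsilon'$. In both cases, every $a<D$ satisfies $\phi_a\ge\tau_a-v\ge-2t-\varepsilon'$. Thus $|\phi_a|\le2t+\varepsilon'$.

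Now (7) gives $t\le(2t+\varepsilon')/4+4k\varepsilon$, and so $t=O(\varepsilon')$. Hence all active labels are within $O(\varepsilon')$ of their reference values.

*Rounding.* Give each active player her reference label and the signal $w_iq_{iD}/(q_{i0}+q_{iD})$, where $q_{i0}$ is her probability for strategy 0. Complete this to a clean profile. By (7), every position moves by $O(n\varepsilon')$. So $\mathbb EF_i$ changes by $O(n^2H\varepsilon')$, which is at most $\eta/2$ when $c$ is small.

If $f_i>\eta$ in the clean profile, then strategy $D$ had advantage more than $\kappa\eta/2>\varepsilon$ in the equilibrium. So $q_{i0}=0$, and the rounded signal is $w_i$. The other implication is symmetric. ∎

**Step 2: Choosing the functions $F_i$.** Call a number *moderate* if it is at most $2^{O(d\log n)}$. We will choose $1/\gamma$ and $1/\eta$ to be moderate.

The first coordinates of the reference positions take at most $d+5$ values. The gate players, the absorbers, the ballast players, and the individual controllers all use different values. Apply Lemma 4.2 to the Lagrange polynomials of these values. In any clean profile, a player can then read exactly, with a function of moderate size, the total displacement of the other players in any of these groups. In particular, an absorber can read each $\lambda_r$. An active player can also read her own displacement, because

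$$\Delta_i=-\frac{W-1}W\sum_{b\text{ ballast}}\Delta_b-\sum_{j\ne i\text{ active}}\Delta_j.$$

Let $x$ be the vector of all signals, and note that $\mathbb E\binom{Z_D}r=e_r(x_{-i})$ for player $i$. For $r=1,2,3$, define

$$P_r=\sum_{j\text{ gate player or absorber}}\Big(\big(x_j-\tfrac12\big)^r-\big(x_j^0-\tfrac12\big)^r\Big).$$

We choose $F_i$ for the absorbers and controllers so that, in every clean profile:

- an absorber has $f_i=(\text{her target})-x_i$;
- controller 1 has $f_i=-P_1$;
- controller 2 has $f_i=e_2(x_{-i})-e_2(x^0)$;
- controller 3 has $f_i=e_3(x^0)-e_3(x_{-i})$.

It remains to treat the gate players. A product of Lagrange polynomials, one for each coordinate, gives a polynomial $\varphi_l$ that equals 1 at the reference position of gate player $l$, and 0 at all other reference positions. It has degree $O(d)$ and norm $(4kd)^{O(d)}$.

Let $\Lambda_i$ be the function given by Lemma 4.2 for $\sum_l\omega_{il}\varphi_l$ and the players other than $i$. Let $L\ge n$ be a moderate upper bound on all of the resulting constants $C$. Note that $L$ can be chosen independently of $\eta$.

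Next, the polynomials $\pi_r(z)=\sum_{j=0}^r(-z)^je_{r-j}(x^0)$, for $r=0,\dots,3$, have degree $r$ and leading coefficient $\pm1$. So there are numbers $a_{ir}$ of size $n^{O(1)}$ with $\sum_ra_{ir}\pi_r(z)=-(z-x_i^0)^3$. Gate player $i$ receives

$$F_i(Z)=\sum_{r=0}^3a_{ir}\binom{Z_D}r+\gamma^2\big(\Lambda_i(Z)+\gamma c_i\big).$$

Finally, we set $\gamma=c'L^{-5}$ for a sufficiently small constant $c'$, and $\eta=\gamma^3n^{-c''}$ for a sufficiently large integer constant $c''$.

### 4.4 Correctness

Fix a clean profile that satisfies (6). Let $h$ be the largest absolute displacement of a gate player. We write $\xi$ for any quantity of absolute value at most $n^{O(1)}\eta$, where the exponent does not depend on $c''$.

**Lemma 4.4 (Moment Lemma).** *We have $e_r(x)=e_r(x^0)+\xi$ for $r\le3$, and every player has displacement $O(h+|\xi|)$.*

*Proof.* By (6), each absorber is within $\eta$ of her target. Hence

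$$\begin{aligned}
P_1&=n_1(\lambda_1-\tfrac12)+\tfrac12n_3(\lambda_3-\tfrac12)+G_1+\xi,\\
P_2&=n_1(\lambda_1-\tfrac12)^2+2n_3(\lambda_2^2-\tfrac14)+\tfrac14n_3(\lambda_3^2-\tfrac14)+G_2+\xi,\\
P_3&=n_1(\lambda_1-\tfrac12)^3+\tfrac18n_3(\lambda_3^3-\tfrac18)+G_3+\xi,
\end{aligned}$$

where the contributions of the gate players satisfy $|G_r|\le Mh\le M$. Write $h_r=|\lambda_r-1/2|$. We consider the controllers in order.

*Controller 1.* If $\lambda_1=1$ then $P_1>1$, and if $\lambda_1=0$ then $P_1<-1$. So (6) rules out both $f_i>\eta$ and $f_i<-\eta$, and therefore $|P_1|\le\eta$. It follows that

$$n_1h_1\le n_3h_3/2+Mh+|\xi|\le n_3.\tag{8}$$

Thus $h_1\le1/n_3$, and the first terms of $P_2$ and $P_3$ are at most 1 in absolute value. It also follows that the controllers and the ballast players have displacement $O(\eta)$.

*Controller 2.* Let $s_r=\sum_jx_j^r$. The change in $s_1$ from its reference value is now $\xi$, and the change in $s_2$ is $P_2+\xi$. Since $e_2=(s_1^2-s_2)/2$, and since the controller's own signal is $O(\eta)$, she has $f_i=-P_2/2+\xi$.

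If $\lambda_2=1$, then $P_2\ge3n_3/2-n_3/16-M-1>1$. If $\lambda_2=0$, then $P_2\le2-n_3/2+3n_3/16+M<-1$. As before, $|f_i|\le\eta$, and so $P_2=\xi$.

*Controller 3.* The change in $s_3$ is now $P_3+\xi$. Since $e_3=(s_1^3-3s_1s_2+2s_3)/6$, she has $f_i=-P_3/3+\xi$.

If $\lambda_3=1$, then $P_3\ge27M-2>1$. If $\lambda_3=0$, then $P_3\le1-3M+|\xi|<-1$. So $P_3=\xi$, and the first claim follows.

For the second claim, note that $|\lambda_3^3-1/8|\ge h_3/4$. The equation for $P_3$ gives

$$n_3h_3/32\le n_1h_1/n_3^2+Mh+|\xi|.$$

Together with (8), this gives $h_3=O(h+|\xi|)$, and then $n_1h_1/n_3=O(h+|\xi|)$. Finally, $|\lambda_2^2-1/4|\ge h_2/2$ and $n_1h_1^2\le n_1h_1/n_3$, so the equation for $P_2$ gives $h_2=O(h+|\xi|)$. Each absorber therefore has displacement $O(h+|\xi|)$. ∎

**Lemma 4.5 (Gate Lemma).** *The numbers $y_i=\Delta_i/\gamma$, for the gate players $i$, solve the cubic system.*

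*Proof.* The identity $e_r(x_{-i})=\sum_{j=0}^r(-x_i)^je_{r-j}(x)$ and Lemma 4.4 give $e_r(x_{-i})=\pi_r(x_i)+\xi$. Therefore

$$f_i=-\Delta_i^3+\gamma^2\big(\mathbb E\Lambda_i+\gamma c_i\big)+\xi.\tag{9}$$

The middle term is at most $2\gamma^2L$ in absolute value. If $x_i=0$ then $\Delta_i\le-1/(2kd)$, and if $x_i=w_i$ then $\Delta_i\ge1/3$. In both cases the cubic term dominates, and the sign of $f_i$ points away from that endpoint. So (6) gives $|f_i|\le\eta$.

It follows from (9) that $h^3\le3\gamma^2L$. By Lemma 4.4, every displacement is $O(\gamma^{2/3}L^{1/3})$. Lemma 4.2 now gives

$$\mathbb E\Lambda_i=\gamma\sum_l\omega_{il}y_l\pm O(\gamma^{4/3}L^{5/3}).$$

By the choice of $\gamma$, the error here is at most $\gamma/200$. By the choice of $\eta$, we have $|\xi|+\eta\le\gamma^3/200$. Dividing (9) by $\gamma^3$ yields (4). ∎

**Hardness result.** All of the functions $F_i$ have moderate size, and their tables can be computed in polynomial time. So Lemma 4.3 gives a game with $1/\varepsilon=2^{O(d\log n)}=2^{O(m^{1/D}\log m)}$. By Lemmas 4.5 and 4.1, every $\varepsilon$-WSNE yields a solution of the Pure-Circuit instance. This proves Theorem 2.2.

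## 5 Running-Time Lower Bounds

### 5.1 A Linear-Size Reduction to Pure-Circuit

A quasilinear reduction from End-of-Line to generalized circuits has been announced as part of a PCP theorem for PPAD [Ope26]. We do not need tolerance to faulty gates, and a short direct argument suffices.

We start from the reduction of Chen and Deng [CD09]. It turns an End-of-Line instance of size $N$ into a colouring of the grid $\{0,\dots,2^\ell-1\}^2$, where $\ell=O(N)$, with colours $A$, $B$, and $C$. The bottom row has colour $B$, the rest of the left column has colour $A$, and the rest of the boundary has colour $C$. Any unit square that contains all three colours yields a solution.

In their construction, the colour of a point is found with $O(1)$ evaluations of the End-of-Line circuits, and $O(1)$ additions, comparisons, and divisions by constants. So the colouring has a Boolean circuit of size $O(N)$. Of our results, only Theorem 2.3 and Corollary 5.2 use this size bound.

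**Lemma 5.1.** *End-of-Line instances of size $N$ reduce in polynomial time to Pure-Circuit instances with $O(N)$ nodes.*

*Proof.* We represent each coordinate in the reflected Gray code. Gray codes with one unstable bit are also used in metastability-containing circuits [BLM20]. Define $\mathrm{val}_0=0$. For bits $g_j,\dots,g_1$, let $\mathrm{val}_j=\mathrm{val}_{j-1}$ if $g_j=0$, and $\mathrm{val}_j=2^j-1-\mathrm{val}_{j-1}$ if $g_j=1$.

**Step 1: Decoding stage.** From a single node $z_\ell$ we produce bits $g_\ell,\dots,g_1$. For $j=\ell,\dots,1$, feed $z_j$ to a PURIFY tree with three leaves. Let $g_j$ be the majority of the leaves, computed as an OR of pairwise ANDs. Let $z_{j-1}$ be the AND of two nodes: the OR of the leaves, and the negation of the AND of the leaves.

We claim that the following hold for each $j$.

- If $z_j=0$ or $z_j=1$, then $g_j,\dots,g_1$ are pure, and $\mathrm{val}_j$ equals 0 or $2^j-1$, respectively.
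- In all cases, at most one of these bits is $\bot$, and its two completions give consecutive values.

We use induction on $j$. If $z_j$ is pure, then $g_j=z_j$ and $z_{j-1}=0$, which gives the first claim. The second claim is inherited from $j-1$ when $g_j$ is pure. If $g_j=\bot$, then no two pure leaves agree. At least two leaves are pure, so one leaf is 0 and another is 1. Hence $z_{j-1}=1$, and the two completions have values $2^{j-1}-1$ and $2^{j-1}$.

We build two decoders, with input nodes $X$ and $Y$, for the horizontal and vertical coordinates.

**Step 2: Circuit stage.** Feed every decoded bit to a PURIFY tree with seven leaves, which gives seven copies of the point. Call a copy *good* if all of its bits are pure. At most two decoded bits are $\bot$, and each spoils at most one copy. So at least five copies are good, and all good copies lie in one unit square.

On each copy, convert the Gray code to binary by prefix parities. Then compute two bits, which say whether the colour is $A$ and whether it is $B$.

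**Step 3: Feedback stage.** Let $X$ be the OR, over all triples of copies, of the AND of their $A$-bits. Then $X=1$ if three good copies have colour $A$, and $X=0$ if no good copy does. Define $Y$ in the same way from the $B$-bits. The instance has $O(N)$ nodes.

**Correctness.** Suppose that no good copy has colour $C$. Then three good copies have colour $A$, or three have colour $B$. In the first case $X=1$, so they lie in the right column, where $A$ does not occur. In the second case $Y=1$, so they lie in the top row, where $B$ does not occur.

Suppose that no good copy has colour $A$. Then $X=0$, so all good copies lie in the left column, and hence have colour $B$. But then $Y=1$, so they lie in the top row, which is a contradiction.

Finally, if no good copy has colour $B$, then $Y=0$. So the good copies lie in the bottom row, where every point has colour $B$, which is again a contradiction. Thus the good copies contain all three colours. ∎

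### 5.2 The Lower Bounds

*Proof of Theorem 2.3.* Take an End-of-Line instance of size $N$. Apply Lemma 5.1, then Theorem 2.2 with $D+1$ strategies, and then Lemma 2.4. We obtain a game $G$ with $k$ strategies and an $\varepsilon$ with $\log(|G|/\varepsilon)=O(N^{1/D}\log N)$, such that every $\varepsilon$-NE yields a solution.

An algorithm with the stated running time would therefore solve End-of-Line in time $\exp(N^{1-\delta/D}\,\mathrm{polylog}\,N)$, which contradicts the hypothesis. Since $D\ge2$, an FPTAS is such an algorithm with $\delta=1$. ∎

**Corollary 5.2.** *Assume ETH for PPAD, and let $k\ge3$ and $\delta>0$. No polynomial-time algorithm finds an $n^{-1-\delta}$-NE, or an $n^{-\delta}$-WSNE, in anonymous games with $k$ strategies.*

*Proof.* Given a game and $\varepsilon$, pad it to $\bar n=\max\{n,\lceil(3/\varepsilon)^{1/\delta}\rceil\}$ players. By Lemma 2.4, either algorithm would then give an FPTAS. ∎

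If we allow more strategies, then a much weaker assumption suffices.

**Corollary 5.3.** *If anonymous games with $k$ strategies have an FPTAS for every constant $k$, then every problem in PPAD can be solved in time $2^{O(N^\delta)}$ for every $\delta>0$.*

*Proof.* The problem reduces to Pure-Circuit with $O(N^c)$ nodes, for some constant $c$. Apply Theorem 2.2 with an odd $k>1+c/\delta$, followed by Lemma 2.4. ∎
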